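\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{examp}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\newenvironment{pf}[1][Proof]{\par\noindent{\it #1:}\quad}{\hfill$\square$\par\vskip 12pt}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\cD}{\overline{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Worldsheets and Automatic Analyticity]{Pseudo Algebras of Worldsheets and Automatic Analyticity}
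\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the analytic axioms of unitary conformal field theory are consequences of the algebraic ones. Any assignment of bounded operators to worldsheets which respects sewing and reflection up to scalars is real analytic in the moduli, up to scalars, and carries two commuting Virasoro algebras. No continuity, measurability, or local boundedness is assumed. As a consequence, every reflection positive multiplicative function on closed Riemannian surfaces with the Liouville anomaly is real analytic. We also show that every modular functor on the discrete pseudo algebra of worldsheets, over any field, is projectively flat, and that the unitary theories based on a modular functor are analytic in projectively flat frames.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Segal's definition of a conformal field theory \cite{segal} has an algebraic part and an analytic part. The algebraic part says that a theory assigns an operator to each {\it worldsheet}, that is, to each compact Riemann surface with parametrized boundary, and that sewing of worldsheets corresponds to composition of operators. The analytic part says that the operator varies continuously, or holomorphically, with the worldsheet.

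Pseudo algebras over 2-theories were invented to make this definition precise. Hu and Kriz \cite{hukriz} and Fiore \cite{fiorememoir} described disjoint union and sewing as a pseudo algebra, and the appropriate coherence diagrams were selected in \cite{fhk}. In \cite{fiore}, Fiore compared pseudo algebras with pseudo double categories, and organized the worldsheets into a pseudo double category $\mathbb{W}$. These structures are discrete. To recover the analytic part one has to consider worldsheets in families, so modular functors and conformal field theories are defined in \cite{hukriz}, \cite{fiorememoir}, and \cite{fhk} as morphisms of {\it stacks} of pseudo algebras.

It is the analytic part which connects the definition to physics. The stress tensor, the Virasoro algebra, and the flat connection on conformal blocks are all obtained by differentiating with respect to the worldsheet. How much of this is already contained in the discrete pseudo algebra? One might expect very little. A discontinuous additive function of the area gives a field theory on Riemannian surfaces which satisfies every algebraic axiom, including reflection positivity, and is nowhere continuous. On the other hand, algebra sometimes does force regularity. Van der Waerden showed in \cite{vdw} that finite-dimensional unitary representations of compact semisimple Lie groups are automatically continuous.

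We prove that for unitary conformal field theories the discrete pseudo algebra contains all of it. There are three main results.

First, suppose that a bounded operator, defined up to a scalar, is assigned to each connected worldsheet with boundary, so that sewing goes to composition and reflection goes to the adjoint. Then the operators, suitably scaled, are real analytic functions of the moduli in the operator norm (Theorem \ref{main}), and their derivatives are two commuting unitary representations of the Virasoro algebra (Theorem \ref{virasoro}). We assume no continuity, measurability, or local boundedness. We also assume nothing about the spectrum, the uniqueness of the vacuum, or the form of the anomaly.

Second, there is a consequence whose statement mentions no Hilbert space. Friedan and Shenker proposed in \cite{friedanshenker} to describe a theory by its partition function, which they required to be real analytic on moduli space. We prove in Theorem \ref{partition} that {\it any} function on closed Riemannian surfaces which is multiplicative, reflection positive, and has the Liouville anomaly is real analytic. This is an analogue of Widder's theorem \cite{widder} that a continuous function $f$ with positive kernel $f(s+t)$ is analytic, except that continuity is now a conclusion.

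Third, Segal proved in Section 5 of \cite{segal} that a holomorphic modular functor has a projectively flat connection. We prove in Theorem \ref{flat} that this holds without holomorphy and over any field. In Theorem \ref{weak} we extend the first result to unitary theories based on a modular functor.

In the general treatments known to us, regularity is a hypothesis. The derivations of the Virasoro algebra from sewing in \cite{segal} and \cite{gawedzki} assume it, as does Huang's comparison of vertex operator algebras with spheres with tubes \cite{huang}. The recent classification of real anomalies by Maibach and Peltola \cite{maibachpeltola} assumes smoothness. Regularity has been proved for particular constructions: for Liouville theory in \cite{bgkr}, and for representations which come from the Virasoro algebra in \cite{henriquestener}. McNamara and Wang \cite{mcnamarawang} have recently reconstructed a field theory from a reflection positive partition function. We use the first step of that construction, which goes back to \cite{bhmv} and \cite{cdmw}.

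We begin with theories defined up to scalars. Section \ref{worldsheets} contains the definitions and reduces the problem to annuli. In Section \ref{mobius} we show that the M\"obius annuli act analytically. Their semigroup is the one used by L\"uscher and Mack \cite{luschermack}, who assumed continuity. The difficulty is to pass from there to all annuli. The boundary parametrizations are analytic, so the usual arguments with compactly supported diffeomorphisms are not available. We prove instead, in Section \ref{coordinates}, that a change of coordinate cannot raise the scaling dimension of a local field. For a change of coordinate which preserves a line, reflection positivity gives an energy bound on each side of the line, and a Phragm\'en--Lindel\"of argument converts the two bounds into a bound on the dimension. The idea of recognizing pointlike fields by energy bounds is due to Fredenhagen and Hertel \cite{fredenhagenhertel}. Siegel's linearization theorem \cite{siegel} then handles every change of coordinate. Analyticity and the Virasoro relations follow in Section \ref{analyticity}. Partition functions are treated in Section \ref{partitionsection}, and modular functors in Section \ref{modular}.

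Positivity is essential to our proofs of analyticity, and we do not know whether non-unitary theories are automatically continuous. We also do not classify the discontinuous one-dimensional modular functors.

\section{Worldsheets and Abstract Conformal Field Theories}\label{worldsheets}

We first remove all topology from Segal's definition and state the main theorem. Then we show that any family of worldsheets is locally obtained by varying annuli at the boundary.

We write $D$ for the open unit disk and put $\iota(z)=1/\bar z$ and $\tau_b(z)=z+b$. A nonzero complex number $q$ also denotes the map $z\mapsto qz$, and juxtaposition of maps is composition. Inner products are antilinear in the first variable. The notation $T\doteq T'$ means that $T$ is a nonzero multiple of $T'$. {\it Analytic} means real analytic, and for operator-valued functions it refers to the operator norm.

\begin{defn}
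A {\it worldsheet} is a compact Riemann surface $X$ together with an analytic parametrization by $S^1$ of each boundary circle. A circle is {\it inbound} if its parametrization extends to a holomorphic map $\{1\le|z|<1+\varepsilon\}\to X$, and {\it outbound} otherwise.\footnote{The two words are used in the opposite way in \cite{fiore}.} Replacing a parametrization $p(z)$ by $p(1/z)$ {\it reverses} the circle. An outbound circle is {\it sewn} to an inbound circle by identifying points with the same parameter. The {\it reflection} $X^\dagger$ is $X$ with the conjugate complex structure and the same parametrizations. It exchanges inbound and outbound circles.
\end{defn}

\begin{examp}
The closed disk $\cD$ has one outbound circle. Let $\cE$ be the semigroup of maps $f$ which are holomorphic and injective near $\cD$ and satisfy $f(\cD)\subset D$. The annulus $A_f=\cD\setminus f(D)$ has an inbound circle parametrized by $f$ and an outbound circle parametrized by the identity. If $Y\circ X$ denotes the result of sewing the outbound circles of $X$ to the inbound circles of $Y$, then
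$$A_f\circ A_g\cong A_{fg},\qquad A_f\circ\cD\cong\cD.$$
Applying $\iota$ to $A_g^\dagger$ gives
\begin{equation}\label{double}
A_g^\dagger\circ A_f\cong\PP\setminus\big(f(D)\cup\iota g(D)\big),
\end{equation}
with inbound parametrization $f$ and outbound parametrization $\iota g$. We put $m^\dagger=\iota m^{-1}\iota$. The M\"obius transformations in $\cE$ form an open subsemigroup $\cS$ of $PSL_2(\C)$, and $A_m^\dagger\cong A_{m^\dagger}$ for $m\in\cS$.
\end{examp}

\begin{defn}\label{cft}
An {\it abstract unitary conformal field theory} consists of a Hilbert space $H\ne0$ and, for each connected worldsheet $X$ with nonempty boundary, a bounded operator
$$Z(X):H^{\otimes In(X)}\longrightarrow H^{\otimes Out(X)},$$
defined up to a nonzero scalar and invariant under isomorphisms of worldsheets. We require the following.
\begin{enumerate}
\item If one outbound circle of $X$ is sewn to one inbound circle of another worldsheet $Y$, and the result $W$ has nonempty boundary, then $Z(W)\doteq(Z(Y)\otimes1)(1\otimes Z(X))$, composed along the corresponding copy of $H$.
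\item $Z(X^\dagger)\doteq Z(X)^*$.
\item $Z(A_r)$ is injective for $0<r<1$.
\end{enumerate}
\end{defn}

\begin{rmk}\label{nondegenerate}
Axiom (iii) only discards a subspace on which the theory vanishes. Indeed $Z(A_r)\doteq Z(A_{\sqrt r})^*Z(A_{\sqrt r})$, so $Z(A_r)$ and its square have the same kernel. The kernels increase as $r$ decreases, so they are all equal. Every $Z(X)$ factors through some $Z(A_r)$ at each boundary circle, so we may replace $H$ by the orthogonal complement of this kernel.
\end{rmk}

\begin{defn}
A {\it holomorphic family of worldsheets} over a complex manifold $T$ consists of a proper holomorphic submersion $C\to T$ with one-dimensional fibres, and finitely many disjoint holomorphic embeddings $p_i$, over $T$, of a neighborhood of $T\times\cD$ into $C$. Its members are the surfaces $X_t=C_t\setminus\bigcup_ip_{i,t}(D)$. The $i$th circle is parametrized by $p_{i,t}(z)$ or by $p_{i,t}(1/z)$.
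\end{defn}

\begin{thm}\label{main}
Let $Z$ be an abstract unitary conformal field theory, and let $X_t$ be a holomorphic family of connected worldsheets with nonempty boundary. Near each point of the base, the scalars can be chosen so that $t\mapsto Z(X_t)$ is real analytic in the operator norm.
\end{thm}

\begin{examp}
The theorem depends on conformal invariance. Let $\chi:\mathbb{R}\to\mathbb{R}$ be additive and discontinuous, and let $H$ have orthonormal basis $e_0,e_1$. Let a connected {\it Riemannian} cobordism $X$ act by $e_0^{\otimes m}\mapsto e_0^{\otimes n}$ and $e_1^{\otimes m}\mapsto e^{\chi(Area(X))}e_1^{\otimes n}$, and by zero on the other basis vectors (for $m=0$, take the sum). The three axioms hold, but no choice of scalars makes the operators continuous.
\end{examp}

\begin{lem}\label{localform}
Let $X_t$ be as in Theorem \ref{main}, with $t$ near $0\in\C^d$. Then $X_t$ is obtained from a fixed worldsheet $X'$ by sewing to each boundary circle an annulus of the form $N_t=A_{g_t}^\dagger\circ A_{f_t}$. Here $f_0=g_0=r$ for some $r\in(0,1)$, and $f_t(z)$ and $\overline{g_t(\bar z)}$ are holomorphic in $(t,z)$ for $z$ in a fixed neighborhood of $\cD$.
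\end{lem}
\begin{pf}
The centers of the disks form a relatively ample divisor in $C$, so its complement is Stein when the base is a small polydisk. The coordinate vector fields of the base therefore lift to holomorphic vector fields on this complement. Their flows give embeddings $j_t$ of a neighborhood of $X_0$ into $C_t$, holomorphic in $t$, with $j_0$ the inclusion. For $r$ close to $1$ put $X'=C_0\setminus\bigcup_ip_{i,0}(r^{-2}D)$. Then $X_t$ is the union of $j_t(X')$ and one annulus $N_t$ for each boundary circle, and $N_0\cong A_{r^2}$.

Sewing disks to both ends of $N_t$ gives a holomorphic family of spheres, which is locally trivial. Trivialize it so that $N_0=\{r\le|z|\le r^{-1}\}$ with the standard parametrizations. For small $t$ the unit circle still separates the two disks, and the claim follows from (\ref{double}).
\end{pf}

It thus remains to study the operators $Z(A_f)$. We fix an abstract unitary conformal field theory until the end of Section \ref{analyticity}.

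\section{M\"obius Transformations and Local Fields}\label{mobius}

The first source of continuity is the fact that a bounded multiplicative function on $(0,1)$ with positive values is a power. In this section we use it to show that $\cS$ acts analytically, and then we introduce local fields.

The vector $Z(\cD)$ is nonzero, since $A_r$ is obtained by sewing a disk into a pair of pants. Let $\Omega$ be a unit multiple of it. As $Z(A_f)\Omega\doteq\Omega$, there is a unique $U(f)\doteq Z(A_f)$ with $U(f)\Omega=\Omega$. Then
$$U(fg)=U(f)U(g)\quad(f,g\in\cE),\qquad U(m)^*=U(m^\dagger)\quad(m\in\cS).$$
In the second equation, the scalar is determined by the matrix coefficient between $\Omega$ and $\Omega$.

\begin{prop}\label{semigroup}
There is a self-adjoint operator $L\ge0$ with compact resolvent such that $U(r)=r^L$ for $0<r<1$. The restriction of $U$ to $\cS$ is analytic.
\end{prop}
\begin{pf}
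Cut $A_r$ along its middle circle, parametrized in the reverse direction. One piece has two inbound circles and the other has two outbound circles. Hence $U(r)$ is the contraction of a functional on $H\otimes H$ with a vector in $H\otimes H$. It is a product of two Hilbert--Schmidt operators, and so is compact. It is also injective and positive.

Every $m\in\cS$ can be written as $krk'$ with $k,k'\in Aut(D)$, where $r=r(m)\in(0,1)$ is the pseudo-hyperbolic radius of $m(D)$. Since $k^\dagger=k^{-1}$, we have
$$U(m)^*U(m)=U(rk')^*U(rk'),\qquad U(rk')U(rk')^*=U(r)^2.$$
Therefore $\|U(m)\|=\|U(r(m))\|$. Now fix $r$ and let $k$ move from the identity to infinity in $Aut(D)$. The radius of the disk $rkr(D)$ moves from $r^2$ to $0$, so it equals $r^3$ for some $k$. For this $k$,
$$\|U(r)\|^3=\|U(r^3)\|=\|U(rkr)\|\le\|U(rk)\|\,\|U(r)\|=\|U(r)\|^2.$$
Thus $\|U(r)\|\le1$. The operators $U(r)$ can be diagonalized simultaneously. Each eigenvalue is a multiplicative function $(0,1)\to(0,1]$, hence is monotone, hence is $r^\Delta$ for some $\Delta\ge0$. This proves the first claim.

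For $k\in Aut(D)$ and $r<\rho^2<1$ we have
$$U(krk^{-1})=U(k\rho)(r/\rho^2)^LU(\rho k^{-1}),$$
which is analytic in $r$. The generators of the one-parameter semigroups $r\mapsto krk^{-1}$ span $i\,\mathfrak{su}(1,1)$, so they generate $\mathfrak{sl}_2(\C)$ as a real Lie algebra. Let $N$ be an open neighborhood of the identity in $PSL_2(\C)$. We claim that some map
$$(r_1,\dots,r_6)\longmapsto k_1r_1k_1^{-1}\cdots k_6r_6k_6^{-1}$$
has rank $6$ at a point of $(0,1)^6$ whose image $m_0$ lies in $N$. This is Krener's argument \cite{krener}. If a product of $j<6$ factors parametrizes a $j$-dimensional submanifold of $N$, then the left invariant vector fields of the generators are not all tangent to it everywhere. One more factor, with $r_{j+1}$ close to $1$, raises the rank.

Hence $U$ is analytic near $m_0$. Given $m\in\cS$, choose $N$ with $mN^{-1}\subset\cS$. Then $U(x)=U(mm_0^{-1})U(m_0m^{-1}x)$ is analytic for $x$ near $m$.
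\end{pf}

\begin{notation}
Let $H_E$ be the eigenspace of $L$ for the eigenvalue $E$. Put
$$F_\Delta=\bigoplus_{E\le\Delta}H_E,\qquad F=\bigcup_\Delta F_\Delta,\qquad V=\bigcap_{0<r<1}r^LH,\qquad \widehat H=\prod_EH_E,$$
so that $F\subset V\subset H\subset\widehat H$. Let $P_\Delta:\widehat H\to F_\Delta$ be the projection. We think of the elements of $V$ as {\it local fields}, since they can be created inside an arbitrarily small circle.

Let $f$ be a holomorphic germ at $0$ with $f'(0)\ne0$, and let $x\in V$. Choose $s,r\in(0,1)$ so small that $sfr\in\cE$, and define
$$f\cdot x=s^{-L}U(sfr)r^{-L}x\in\widehat H.$$
This does not depend on $s$ and $r$. If $f(0)\in D$ we may omit $s$, so that $f\cdot x\in H$ and $U(e)(f\cdot x)=(ef)\cdot x$ for $e\in\cE$.

Let $G$ be the group of germs with $g(0)=0$ and $g'(0)\neq 0$. For $g\in G$ and any $s\in(0,1)$ we have $s^{-1}gr\in\cE$ when $r$ is small. It follows that $g\cdot x\in V$ and $(fg)\cdot x=f\cdot(g\cdot x)$. In particular $G$ acts on $V$. The subgroup $\C^\times$ commutes with dilations, so it preserves each $H_E$.
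\end{notation}

\begin{lem}\label{sl2}
The space $F$ carries two commuting unitary representations $L_0,L_{\pm1}$ and $\bar L_0,\bar L_{\pm1}$ of $\mathfrak{sl}_2$, with $L=L_0+\bar L_0$. Call a unit vector $w\in F$ {\it quasi-primary of weights $(h,\bar h)$} if $L_1w=\bar L_1w=0$, $L_0w=hw$, and $\bar L_0w=\bar hw$. Then $h,\bar h\ge0$, and $F$ is spanned by the vectors
$$w_{kl}=\frac{L_{-1}^k\bar L_{-1}^l\,w}{k!\,l!},\qquad\text{with}\qquad\|w_{kl}\|^2=\frac{(2h)_k(2\bar h)_l}{k!\,l!},$$
as $w$ runs through the quasi-primary vectors. For such $w$ and any M\"obius transformation $m$ with $m(0)\ne\infty$,
\begin{equation}\label{coherent}
m\cdot w=m'(0)^h\,\overline{m'(0)}^{\,\bar h}\sum_{k,l}m(0)^k\,\overline{m(0)}^{\,l}\,w_{kl}.
\end{equation}
\end{lem}
\begin{pf}
For $v\in F$, the vector $m\cdot v\in H$ is analytic in $m$ near the identity, by Proposition \ref{semigroup}. Write its derivative along the vector field $az^{n+1}\partial_z$ as $(aL_n+\bar a\bar L_n)v$. Conjugation by dilations shows that $L_n$ and $\bar L_n$ map $H_E$ to $H_{E-n}$. For $v,v'\in F$ and $m,m'$ near the identity we have
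$$\ip{v'}{m\cdot v}=\ip{m^\dagger\cdot v'}{v},\qquad\ip{v'}{(mm')\cdot v}=\ip{m^\dagger\cdot v'}{m'\cdot v}.$$
The first equation holds whenever $m(0)\neq\infty$. Differentiating the two equations gives $L_n^*=L_{-n}$, $[L_j,L_n]=(j-n)L_{j+n}$, the same relations for $\bar L_n$, and $[L_j,\bar L_n]=0$. The statements about $w_{kl}$ are the standard description of unitary lowest weight modules. The difference $h-\bar h$ is an integer since $\C^\times$ acts.

Put $n_a(z)=z/(1-az)$. For $v\in H_E$, the component of $n_a\cdot v$ in $H_{E'}$ is analytic at $a=0$ and homogeneous of degree $E-E'$ in $a$. It therefore vanishes for $E'>E$. So $n_a$ acts on $F_E$, necessarily by $\exp(aL_1+\bar a\bar L_1)$. Since $\tau_b^\dagger=n_{\bar b}$, the translation $\tau_b$ acts by $\exp(bL_{-1}+\bar b\bar L_{-1})$. Formula (\ref{coherent}) follows by writing $m=\tau_{m(0)}\,m'(0)\,n_a$.
\end{pf}

So far we have only used a six-dimensional family of annuli. We turn next to the others.

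\section{Changes of Coordinate}\label{coordinates}

The purpose of this section is to prove that $G$ acts on each $F_\Delta$ through a finite-dimensional Lie group. The main step is to show that $G$ preserves $F_\Delta$ at all.

\begin{notation}
Let $\sigma(z)=-\bar z$ be the reflection in the imaginary axis. A germ $g\in G$ is {\it symmetric} if $g\sigma=\sigma g$ and $g'(0)>0$. The transformations
$$\kappa_\pm(z)=\frac{1\mp z}{1\pm z}$$
map the half-planes $\pm\re z>0$ onto $D$, send $0$ to $1$, and satisfy $\kappa_\pm\sigma=\iota\kappa_\pm$. Thus $\kappa_\pm\cdot x$ is the local field $x$ placed on the unit circle, seen from either side of the imaginary axis.
\end{notation}

\begin{lem}\label{energybound}
If $g$ is symmetric and $v\in H_\Delta$, then $x=g\cdot v$ satisfies
$$\|P_E(\kappa_\pm\cdot x)\|=O(E^\Delta)\qquad(E\to\infty).$$
\end{lem}
\begin{pf}
We have $\kappa_-g=\kappa_+g^-(-1)$, where $g^-(z)=-g(-z)$ is symmetric, and $-1$ preserves $H_\Delta$. So it suffices to treat $\kappa=\kappa_+$. Replacing $g$ by $gr$, we may assume that $g$ is injective near $\cD$ and that $|g|\le\frac14$ on $\cD$. Then $g$ maps the right half of $D$ into the right half-plane, and $\frac12\kappa g\in\cE$. Put
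$$\Psi(t)=(\kappa g\tau_t)\cdot v\qquad(-1<t<1).$$
We have to estimate $\Psi(0)$, and we know that $\Psi(t)\in H$ for $t>0$.

By Proposition \ref{semigroup} there is $t_0\in(0,\frac18)$ such that the function $b\mapsto U(\tau_b\frac12)$ of a real variable extends holomorphically to a neighborhood of $\{|b|\le3t_0\}$. Since $2^{-L}\Psi(t)=2^\Delta U(\frac12\kappa g)U(\tau_t\frac12)v$, each $P_E\Psi$ extends holomorphically to this disk, and
\begin{equation}\label{crude}
\|P_E\Psi(t)\|\le C\,2^E\qquad(|t|\le3t_0).
\end{equation}
Here and below, $C$ denotes constants independent of $E$ and $t$.

Next we compute $K(t,t')=\ip{\Psi(t')}{\Psi(t)}$ for $t,t'\in(0,1)$. For small $r$ put $f=\tau_tr$ and $f'=\tau_{t'}r$, and consider the pair of pants
$$Y=\cD\setminus\big(f(D)\cup\sigma f'(D)\big).$$
It has an inbound circle parametrized by $f$, an outbound circle parametrized by $\sigma f'$, and the outbound unit circle. Filling the two small holes gives $\cD$. So we can normalize $Z(Y):H\to H\otimes H$ by $(\ip{\Omega}{\cdot}\otimes1)Z(Y)\Omega=\Omega$, where the second factor belongs to the unit circle. The vector
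$$y(t,t')=r^{-2\Delta}\big(\ip{v}{\cdot}\otimes1\big)Z(Y)v\in H$$
does not depend on $r$.

We apply $\kappa^{-1}$ to (\ref{double}) and use $\iota\kappa g=\kappa g\sigma$ to obtain
$$A_{\kappa gf'}^\dagger\circ A_{\kappa gf}\cong\PP\setminus\big(gf(D)\cup g\sigma f'(D)\big).$$
The right side is $Y$ with the disk $\PP\setminus g(D)$ sewn to the unit circle by means of $g$. Let $\ell$ be the functional on $H$ which $Z$ assigns to this disk. Then $U(\kappa gf')^*U(\kappa gf)\doteq(1\otimes\ell)Z(Y)$. The matrix coefficient between $\Omega$ and $\Omega$ shows that $\ell(\Omega)\ne0$, and that equality holds if we normalize $\ell(\Omega)=1$. Therefore
$$K(t,t')=\ell\big(y(t,t')\big).$$
All the dependence on $g$ now lies in the single bounded functional $\ell$.

If $\lambda>0$, $b$ is real, and $\tau_b\lambda\in\cE$, then $A_{\tau_b\lambda}\circ Y$ is the pair of pants with parameters $\lambda t+b$, $\lambda t'-b$, $\lambda r$, provided that these are positive. Hence $y(\lambda t+b,\lambda t'-b)=\lambda^{-2\Delta}U(\tau_b\lambda)y(t,t')$. With $y_0=y(\frac12,\frac12)$ we obtain, for $0<t,t'<2t_0$,
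$$K(t,t')=(t+t')^{-2\Delta}\,\ell\Big(U\big(\tau_{(t-t')/2}\tfrac12\big)\,(2t+2t')^Ly_0\Big).$$
Let $\Lambda=\{t\in\C:|t-t_0|<t_0\}$. Since $L\ge0$, the right side is holomorphic on $\Lambda\times\Lambda$ and is bounded there by $C|t+t'|^{-2\Delta}$.

The $H$-valued function $\Psi$ is analytic at $t_0$ by Proposition \ref{semigroup}, say $\Psi(t)=\sum a_n(t-t_0)^n$. The numbers $\|a_n\|^2$ are Taylor coefficients of $K$ at $(t_0,t_0)$. By Cauchy's estimates the series converges in $H$ on all of $\Lambda$, and there $\|\Psi(t)\|^2=K(t,\bar t)$. The two extensions of $P_E\Psi$ agree, so
\begin{equation}\label{fine}
\|P_E\Psi(t)\|\le C(\re t)^{-\Delta}\qquad(t\in\Lambda).
\end{equation}

Finally let $E\ge2$, and apply Hadamard's three circles theorem to $P_E\Psi$ with center $t_0$ and radii $t_0(1-1/E)$, $t_0$, and $2t_0$. On the inner circle (\ref{fine}) gives the bound $CE^\Delta$. On the outer circle we have (\ref{crude}). The middle circle passes through $0$, and the weight of the outer circle is some $\theta\le2/(E\log2)$. Thus
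$$\|P_E\Psi(0)\|\le(CE^\Delta)^{1-\theta}(C2^E)^\theta=O(E^\Delta).$$
\end{pf}

The two energy bounds together force a local field to have finite dimension.

\begin{lem}\label{phragmen}
If $x\in V$ and $\|P_E(\kappa_\pm\cdot x)\|=O(E^\Delta)$ for both signs, then $x\in F_\Delta$.
\end{lem}
\begin{pf}
Let $w$ be quasi-primary of weights $(h,\bar h)$, and put $\delta=h+\bar h$. For $y\in\widehat H$ define the power series
$$R_y(a,b)=\sum_{k,l}\ip{w_{kl}}{y}\,a^kb^l.$$
We have $R_{s^Ly}(a,b)=s^\delta R_y(sa,sb)$. Suppose that $y\in H$ and $\rho=\max(|a|,|b|)<1$. The $w_{kl}$ are orthogonal, so Lemma \ref{sl2} gives
$$|R_y(a,b)|\le\|y\|(1-\rho)^{-\delta},\qquad R_y(\bar z,z)=\ip{\tau_z\cdot w}{y}.$$
In particular $R_x$ is entire, because $x\in V$.

Now let $y=\kappa_\pm\cdot x$. The hypothesis implies $\|s^Ly\|\le C(1-s)^{-\Delta}$ for $\frac12\le s<1$. Taking $s=(1+\rho)/2$, we find that $R_y$ converges on the bidisk and
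\begin{equation}\label{bidisk}
|R_y(a,b)|\le C(1-\rho)^{-\Delta-\delta}.
\end{equation}

To relate $R_y$ to $R_x$, choose $r$ so that $m=\frac12\kappa_\pm r$ lies in $\cS$. Then $2^{-L}y=U(m)r^{-L}x$, so
$$\ip{\tau_z\cdot w}{2^{-L}y}=\ip{(m^\dagger\tau_z)\cdot w}{r^{-L}x}.$$
Here $m^\dagger=r\kappa_\pm^\dagger\frac12$ and $\kappa_\pm^\dagger(a)=\mp(1+a)/(1-a)$. Evaluating the right side with (\ref{coherent}) gives
\begin{equation}\label{transform}
R_y(a,b)=c\,(1-a)^{-2h}(1-b)^{-2\bar h}R_x(\kappa_\pm^\dagger a,\kappa_\pm^\dagger b)
\end{equation}
for a constant $c\ne0$. This holds first for $a=\bar b$ small, and then on the whole bidisk by analytic continuation.

As $a$ runs through $D$, the point $A=\kappa_\pm^\dagger a$ runs through the half-plane $\mp\re A>0$. We have $|1-a|=2/|1\mp A|$ and $1-|a|^2=4|\re A|/|1\mp A|^2$. Fix $\lambda>0$, and let $\varphi(A)=R_x(A,\lambda A)$. Using (\ref{bidisk}) and (\ref{transform}) with both signs, we obtain
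$$|\varphi(A)|\le C|A|^{\Delta-\delta}\,|\cos\arg A|^{-\Delta-\delta}\qquad(|A|\ge1,\ \re A\ne0).$$
Since $\log|\cos|$ is integrable, the mean of $\log^+|\varphi|$ over the circle $|A|=R$ is $O(\log R)$. By the Poisson--Jensen inequality the entire function $\varphi$ has polynomial growth, so it is a polynomial. The bound on the real axis shows that it has no terms of degree greater than $\Delta-\delta$.

The coefficient of $A^n$ in $\varphi$ is $\sum_{k+l=n}\lambda^l\ip{w_{kl}}{x}$, and $\lambda$ is arbitrary. Hence $\ip{w_{kl}}{x}=0$ whenever $\delta+k+l>\Delta$. As $w$ varies, these vectors $w_{kl}$ span all $H_E$ with $E>\Delta$.
\end{pf}

To remove the hypothesis of symmetry we use Siegel's theorem \cite{siegel}: if $\alpha$ is Diophantine, then every germ in $G$ with derivative $e^{2\pi i\alpha}$ is conjugate in $G$ to its linear part. The relation between this problem and pairs of analytic arcs goes back to Pfeiffer \cite{pfeiffer}.

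\begin{lem}\label{generation}
The group $G$ is generated by $\C^\times$ and the symmetric germs.
\end{lem}
\begin{pf}
Let $\omega=e^{\pi i\alpha}$ with $\alpha=(\sqrt5-1)/2$. It suffices to consider $g\in G$ with $g'(0)=\omega$. The germ $\phi=g\sigma g^{-1}\sigma$ is holomorphic with derivative $\omega^2$. By Siegel's theorem $\phi=h\omega^2h^{-1}$ for some $h\in G$ with $h'(0)=1$, and $h$ is unique because $\omega^2$ is not a root of unity. Since $\sigma\phi\sigma=\phi^{-1}$ and $\sigma\omega^2\sigma=\omega^{-2}$, the germ $\sigma h\sigma$ has the same properties as $h$. Therefore $h$ is symmetric. Now
$$g\sigma g^{-1}=\phi\sigma=h\omega^2\sigma h^{-1}=(h\omega)\sigma(h\omega)^{-1}.$$
So $k=(h\omega)^{-1}g$ is symmetric as well, and $g=h\omega k$.
\end{pf}

For $m\ge1$, let $G_m$ be the normal subgroup of germs $z+O(z^{m+1})$.

\begin{thm}\label{jets}
The group $G$ preserves $F_\Delta$. If $m>\Delta$, then $G_m$ acts trivially on $F_\Delta$, and the resulting representation of the real Lie group $G/G_m$ is analytic. The action of $g\in G_1$ on $F_\Delta$ is a polynomial of degree at most $\Delta$ in the Taylor coefficients of $g$ and their conjugates.
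\end{thm}
\begin{pf}
The germs which preserve the finite-dimensional space $F_\Delta$ form a subgroup. It contains $\C^\times$, and it contains the symmetric germs by Lemmas \ref{energybound} and \ref{phragmen}. By Lemma \ref{generation} it is $G$.

For $g\in G_1$, the germ $\frac12g$ is conjugate to $\frac12$ by Koenigs' theorem \cite{milnor}. On each graded piece of the filtration, $\frac12$ acts by a scalar. So $g$ acts trivially there, that is, $g-1$ strictly lowers the eigenvalues of $L$.

Suppose that $m>\Delta$ and that $G_m$ acts nontrivially on $F_\Delta$. Let $\alpha>0$ be the least number such that some element of $G_m$ has a nonzero block $H_E\to H_{E-\alpha}$ with $E\le\Delta$. Then $\alpha<m$. By minimality, each matrix entry of such a block is a homomorphism $c:G_m\to\C$. Writing $g_r=r^{-1}gr$, we have $c(g_r)=r^\alpha c(g)$. Fix $r$ with $r^\alpha=\frac12$, so that $2r^m<1$. If
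\begin{equation}\label{fixedpoint}
h=h_rh_rg
\end{equation}
has a solution $h\in G_m$, then $c(h)=c(h)+c(g)$, and so $c(g)=0$.

We solve (\ref{fixedpoint}) when $g$ is uniformly close to the identity on $D$. This suffices, since we may replace $g$ by $g_s$ for small $s$. Choose $R\in(1,1/r)$ with $2r^mR^{m+1}<1$. Write $h=\id+\eta$, where $\eta$ lies in the Banach space of bounded holomorphic functions on $D$ which are $O(z^{m+1})$. Then $h_r=\id+\eta_r$, and Schwarz's lemma gives $|\eta_r|\le r^mR^{m+1}\|\eta\|$ on $RD$. The derivative of $\eta_r$ is $O(\|\eta\|)$ there. Equation (\ref{fixedpoint}) reads
$$\eta=(g-\id)+\eta_r\circ g+\eta_r\circ(g+\eta_r\circ g).$$
On the ball $\|\eta\|\le\varepsilon$, the right side has Lipschitz constant at most $(2+O(\varepsilon))r^mR^{m+1}$, which is less than $1$ for small $\varepsilon$. It maps the ball into itself when $\|g-\id\|$ is small enough, so it has a fixed point. Thus $c=0$, a contradiction.

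The representation of $G/G_m$ is analytic on $\C^\times$, hence on each conjugate of $\C^\times$. The Lie algebras of these conjugates span an ideal containing $\C z\partial_z$, and so they span the whole Lie algebra. Canonical coordinates of the second kind now show that the representation is analytic.

Finally, let $g=z+\sum_{n\ge1}a_nz^{n+1}$. The block $H_E\to H_{E'}$ of its action is analytic in the $a_n$, and it is multiplied by $r^{E-E'}$ when each $a_n$ is multiplied by $r^n$. It is therefore a polynomial of degree at most $E-E'$.
\end{pf}

We now control all matrix coefficients of $U$ between vectors of $F$. In the next section we pass to the operator norm.

\section{Analyticity and the Virasoro Algebra}\label{analyticity}

Let $B$ be the Banach space of continuous functions on $\cD$ which are holomorphic in $D$, with the supremum norm. If $0<\rho<1$ and $\eta\in B$ is small, then $(\id+\eta)\rho\in\cE$.

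\begin{prop}\label{norm}
For each $\rho\in(0,1)$, the function $\eta\mapsto U((\id+\eta)\rho)$ is analytic near $0\in B$.
\end{prop}
\begin{pf}
Let $B_2\subset B$ consist of the functions which are $O(z^2)$. We first show that the function is bounded near $0\in B_2$. Choose $\rho_1\in(\rho,1)$, and consider $U(\rho_1^{-1}(\id+\eta)\rho)$ on a small ball in $B_2$. By Theorem \ref{jets} its matrix coefficients between vectors of $F$ are continuous. Its norm is therefore lower semicontinuous, as well as finite. By Baire's theorem the norm is bounded on a nonempty open subset, and this subset contains a polynomial $\eta_0$. Put $h_0=\id+\eta_0$. If the ball is small, then $h_0^{-1}\rho_1\in\cE$. We have
$$(\id+\eta)\rho=(h_0^{-1}\rho_1)\big(\rho_1^{-1}h_0(\id+\eta)\rho\big),$$
and $h_0(\id+\eta)-\id$ is close to $\eta_0$ in $B_2$ when $\eta$ is small. This gives the bound.

Apply this with $\rho_1$ in place of $\rho$, so that $\|U((\id+\eta)\rho_1)\|\le K$ for $\eta\in B_2$ with $\|\eta\|\le\varepsilon$. Put $\vartheta=\rho/\rho_1$, and let $Q_n$ be the spectral projection of $L$ for the interval $(n-1,n]$. Then
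$$U((\id+\eta)\rho)=\sum_{n\ge0}q_n(\eta),\qquad q_n(\eta)=U((\id+\eta)\rho_1)\,\vartheta^LQ_n.$$
By Theorem \ref{jets}, $q_n$ is a continuous polynomial of degree at most $n$ on the real Banach space $B_2$. It is bounded by $K\vartheta^{n-1}$ on the ball of radius $\varepsilon$.

Bernstein's lemma says that a polynomial of degree at most $n$ which is bounded by $1$ on $[-1,1]$ is bounded at $i\delta$ by $(\delta+\sqrt{1+\delta^2})^n\le e^{n\delta}$. We apply it to $s\mapsto q_n(\eta+s\eta'/\delta)$, where $\|\eta\|\le\varepsilon/2$ and $\|\eta'\|\le\delta\varepsilon/2$. It shows that the extension of $q_n$ to the complexification of $B_2$ is bounded by $K\vartheta^{n-1}e^{n\delta}$ on a neighborhood of $0$ which does not depend on $n$. If $\vartheta e^\delta<1$, the series converges uniformly there, and its sum is holomorphic. This proves the proposition for $B_2$.

For general $\eta\in B$ write $\id+\eta=e(\id+\eta_2)$ with $e$ affine and $\eta_2\in B_2$. Both depend holomorphically on $\eta$. Then
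$$(\id+\eta)\rho=(e\rho_1)\big(\rho_1^{-1}(\id+\eta_2)\rho_1\big)\vartheta.$$
The first factor is covered by Proposition \ref{semigroup}, and the rest by the case of $B_2$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{main}]
In the notation of Lemma \ref{localform}, $Z(X_t)$ is a multiple of $Z(X')$ composed with one operator $U(g_t)^*U(f_t)$ at each boundary circle. For $\rho\in(r,1)$ close to $1$ we can write $f_t=(r/\rho)(\id+\eta_t)\rho$, where $\eta_t\in B$ is analytic in $t$ and $\eta_0=0$. The same holds for $g_t$. Now apply Proposition \ref{norm}.
\end{pf}

With analyticity in hand, we can differentiate. By Theorem \ref{jets} and Lemma \ref{sl2}, the formula
$$\frac{d}{ds}\Big|_{s=0}(z+saz^{n+1})\cdot v=(aL_n+\bar a\bar L_n)v\qquad(a\in\C,\ v\in F)$$
defines operators on $F$ for all $n\ge-1$. They map $H_E$ to $H_{E-n}$. For $n\ge2$ we put $L_{-n}=L_n^*$ and $\bar L_{-n}=\bar L_n^*$.

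\begin{thm}\label{virasoro}
The operators $L_n$ and $\bar L_n$ form two commuting unitary representations of the Virasoro algebra on $F$, with central charges $c,\bar c\ge0$. If $\bar L_0=0$, then the scalars in Theorem \ref{main} can be chosen so that $Z(X_t)$ is holomorphic.
\end{thm}
\begin{pf}
Fix $\rho\in(0,1)$. Let $k$ be a holomorphic map close to the identity on an annulus $\rho^2<|z|<\rho^{-2}$. Let $N(k)$ be the worldsheet between the inbound circle $k(\rho z)$ and the outbound circle $z/\rho$. Define $\pi(k):F\to\widehat H$ by
$$\rho^L\pi(k)\rho^L\doteq Z(N(k)),\qquad\ip{\Omega}{\pi(k)\Omega}=1.$$

We uniformize the sphere obtained by gluing two disks along $k$, as in Lemma \ref{localform}. This gives a factorization $k=k_-k_+$, where $k_+$ extends over $\cD$ and fixes $0$, while $k_-$ extends over the exterior of $D$ and is $z+O(1)$ at infinity. The factors depend holomorphically on $k$ in holomorphic families. By (\ref{double}), $N(k)\cong A_{k_-^\dagger\rho}^\dagger\circ A_{k_+\rho}$. So the normalization of $\pi(k)$ is possible, and
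$$\ip{v'}{\pi(k)v}=\ip{k_-^\dagger\cdot v'}{k_+\cdot v}\qquad(v,v'\in F).$$
To first order, the factorization is the splitting of a Laurent series. Hence the derivative of $\pi$ at the identity, in the direction of a Laurent polynomial $\xi=\sum a_nz^{n+1}$, is $T(\xi)=\sum(a_nL_n+\bar a_n\bar L_n)$.

Let $k_s=z+s\xi$ and $k'_t=z+t\xi'$ for small real $s,t$. We cut $N(k_sk'_t)$ along the circle parametrized by $k_s$. The outer piece is $N(k_s)$ with $A_\rho$ removed from its inbound end. The inner piece is isomorphic to $N(k'_t)$ with $A_\rho$ removed from its outbound end. By Theorem \ref{main}, applied to these pieces, $\pi(k_s)^*v'$ and $\pi(k'_t)v$ are analytic functions with values in $H$. The sewing axiom gives
$$\ip{v'}{\pi(k_sk'_t)v}=a(s,t)\,\ip{\pi(k_s)^*v'}{\pi(k'_t)v}.$$
Taking $v=v'=\Omega$ shows that the scalar $a$ is analytic, with $a(s,0)=a(0,t)=1$. Apply $\partial_s\partial_t$ at the origin, and subtract the corresponding equation for $k'_tk_s$. Since $k_sk'_t-k'_tk_s$ is $st(\xi'\partial\xi-\xi\partial\xi')$ up to higher order, we obtain
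$$[T(\xi),T(\xi')]=T(\xi'\partial\xi-\xi\partial\xi')+\text{scalar}.$$
Separate the parts which are linear and antilinear in $\xi$ and $\xi'$. We find that $[L_m,L_n]-(m-n)L_{m+n}$, its analogue for $\bar L$, and $[L_m,\bar L_n]$ are scalars.

Conjugation by $q\in\C^\times$ multiplies $L_n$ by $q^{-n}$ and $\bar L_n$ by $\bar q^{-n}$. So the first two scalars vanish unless $m+n=0$, and the third vanishes unless $m=n=0$, in which case it vanishes by Lemma \ref{sl2}. The Jacobi identity and the relation $[L_1,L_{-1}]=2L_0$ now show as usual that the central term is $\frac{c}{12}(m^3-m)$. Here $c=2\|L_{-2}\Omega\|^2\ge0$, and likewise for $\bar c$.

If $\bar L_0=0$, then all $\bar L_n$ vanish. The representations of Theorem \ref{jets} and the action of translations are then holomorphic. Hence so are $U(f_t)$ and $U(g_t)^*$ in the proof of Theorem \ref{main}.
\end{pf}

\section{Reflection Positive Partition Functions}\label{partitionsection}

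An operator defined up to a scalar carries no information about a closed surface. In this section we fix the scalars by using Riemannian metrics, and we show that the partition function itself is automatically analytic.

A {\it collared worldsheet} is a worldsheet with a smooth conformal metric which equals $|dz|^2/|z|^2$ near each boundary circle, in the coordinate given by the parametrization. Collared worldsheets can be sewn, reflected, and reversed.

\begin{defn}
A {\it reflection positive partition function} of central charge $c\in\mathbb{R}$ is a complex-valued function $\zeta$ on the isomorphism classes of closed oriented smooth Riemannian surfaces such that:
\begin{enumerate}
\item $\zeta(\emptyset)=1$ and $\zeta(X\sqcup Y)=\zeta(X)\zeta(Y)$.
\item For every smooth real function $u$,
$$\zeta(X,e^{2u}\gamma)=\exp\Big(\frac{c}{24\pi}\int_X\big(|du|_\gamma^2+2K_\gamma u\big)\,dA_\gamma\Big)\,\zeta(X,\gamma).$$
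\item If $X_1,\dots,X_N$ are collared worldsheets, each with $n\ge0$ numbered outbound circles and no inbound circles, then the matrix $\zeta(X_i^\dagger\circ X_j)$ is positive semidefinite.
\end{enumerate}
\end{defn}

\begin{thm}\label{partition}
Let $\zeta$ be a reflection positive partition function. Let $C\to T$ be a holomorphic family of closed Riemann surfaces, with an analytic Hermitian metric $\gamma$ on its vertical tangent bundle. Then $t\mapsto\zeta(C_t,\gamma_t)$ is real analytic. In particular, the values of $\zeta$ on hyperbolic metrics form a real analytic function on each Teichm\"uller space.
\end{thm}
\begin{pf}
We first construct an abstract unitary conformal field theory, following \cite{bhmv}, \cite{cdmw}, and \cite{mcnamarawang}. Let $\mathcal{H}_n$ be the Hilbert space spanned by vectors $[X]$, for $X$ as in (iii), with $\ip{[X]}{[Y]}=\zeta(X^\dagger\circ Y)$. Put $H=\mathcal{H}_1$. By (i), disjoint union defines isometries $H^{\otimes n}\to\mathcal{H}_n$. Reflecting a worldsheet with one circle, and then reversing that circle, defines an antiunitary operator $\theta$ on $H$.

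Let $X$ be a collared worldsheet with $m$ inbound and $n$ outbound circles. Define $Z(X)$ by
$$\Big\langle\bigotimes_j[Y'_j],\,Z(X)\bigotimes_i[Y_i]\Big\rangle=\zeta\Big(\bigsqcup_jY_j'^\dagger\circ X\circ\bigsqcup_iY_i\Big).$$
Let $X^{out}$ be $X$ with its inbound circles reversed. The right side is the inner product of $\bigotimes[Y'_j]\otimes\bigotimes\theta[Y_i]$ with $[X^{out}]$ in $\mathcal{H}_{m+n}$. So $Z(X)$ is a well-defined Hilbert--Schmidt operator. By (ii), a different collared metric on $X$ multiplies it by a positive constant.

We check the axioms of Definition \ref{cft}. For the sewing axiom, cap off every circle of the two worldsheets except the pair to be sewn. What remains is the definition of the inner product on $H$. The reflection axiom holds because the matrices in (iii) are Hermitian. Each generator of $H$ lies in the range of some $Z(A_r)$, so the common kernel in Remark \ref{nondegenerate} is zero. If $H=0$, then $\zeta$ vanishes on every nonempty surface and there is nothing to prove. Otherwise $Z$ is an abstract unitary conformal field theory.

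We may assume that the fibres $C_t$ are connected and that $t$ is near $0$. Remove a holomorphic family of disks and apply Lemma \ref{localform}. This gives $C_t\cong X'\circ D_t$, where $D_t=A_{g_t}^\dagger\circ\cD$ is the plane domain with boundary parametrization $b_t=\iota g_t\iota$. Fix collared metrics on $X'$ and $\cD$, and take $\Omega$ to be a positive multiple of $[\cD]$. For any collared metric on $D_t$, the vector $[D_t]$ is a multiple of $\psi_t=U(g_t)^*\Omega$, and $\ip{\Omega}{\psi_t}=1$. Hence
\begin{equation}\label{ratio}
\zeta(X'\circ D_t)=\|[\cD]\|^{-1}\,\zeta(\cD^\dagger\circ D_t)\,\ip{[X'^\dagger]}{\psi_t}.
\end{equation}
The last factor is analytic by the proof of Theorem \ref{main}.

It remains to compare metrics. Let $\chi$ be a cutoff function equal to $1$ near $\partial D_0$. The maps $\phi_t=\id+\chi\cdot(b_tb_0^{-1}-\id)$ are diffeomorphisms $D_0\to D_t$ which match the parametrizations on a fixed collar. We use them to pull everything back to the fixed smooth surfaces $X'\circ D_0$ and $\cD^\dagger\circ D_0$. Give $D_t$ the collared metric obtained by patching the cylindrical metric and $\phi_t^*|dz|^2$ with a fixed partition of unity. This metric, the metric $\gamma_t$, and the round metric on $\cD^\dagger\circ D_t=\PP$ all become analytic functions of $t$ with values in $C^2$ metrics. By (ii), $\zeta(\cD^\dagger\circ D_t)$ is analytic, and $\zeta(C_t,\gamma_t)$ is an analytic multiple of $\zeta(X'\circ D_t)$. The theorem now follows from (\ref{ratio}).
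\end{pf}

\section{Modular Functors}\label{modular}

Lastly we consider theories in which a worldsheet determines a finite-dimensional space of operators. The following definition is Segal's with the holomorphic structure left out. In the language of \cite{hukriz} and \cite{fhk}, it describes a morphism of pseudo algebras, as opposed to a morphism of stacks of pseudo algebras.

\begin{defn}
Let $\Bbbk$ be a field, and let $\Phi$ be a finite set of {\it colors} with a distinguished element $1$. An {\it abstract modular functor} is a functor $M$ from the groupoid of worldsheets to finite-dimensional vector spaces over $\Bbbk$, where $M(X)$ is graded by the colorings of the boundary circles of $X$. It is equipped with natural graded isomorphisms
$$M(X\sqcup Y)\cong M(X)\otimes M(Y),\qquad M(\check X)\cong\bigoplus_{\lambda\in\Phi}M(X)_{\lambda\lambda}.$$
Here $\check X$ is obtained by sewing two circles of $X$, and the subscripts are the colors of those circles. We require the following.
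\begin{enumerate}
\item Performing the same unions and sewings in different orders gives the same isomorphism.
\item For a disk, $M$ is one-dimensional and has color $1$. For an annulus with one inbound and one outbound circle, the part with colors $\lambda,\mu$ has dimension $\delta_{\lambda\mu}$.
\end{enumerate}
\end{defn}

For a worldsheet $\Sigma$, let $\cJ(\Sigma)$ be the set of smooth complex structures on the underlying oriented surface which agree with the given one near the boundary. A {\it diffeomorphism} of worldsheets is understood to preserve the orientation and the parametrizations, and to be holomorphic near the boundary. Such a map $\phi$ is an isomorphism of worldsheets from $J$ to $\phi_*J$.

\begin{thm}\label{flat}
Let $M$ be an abstract modular functor. There is a unique family of graded isomorphisms
$$\Theta(J,J'):M(\Sigma,J)\longrightarrow M(\Sigma,J')\qquad(J,J'\in\cJ(\Sigma)),$$
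each defined up to one scalar in $\Bbbk^\times$, such that:
\begin{enumerate}
\item $\Theta(J',J'')\Theta(J,J')\doteq\Theta(J,J'')$.
\item Up to a scalar, $\Theta$ commutes with the isomorphisms given by diffeomorphisms, disjoint unions, and sewings.
\end{enumerate}
Moreover $M(\phi)\doteq\Theta(J,\phi_*J)$ whenever $\phi$ is isotopic to the identity relative to a neighborhood of the boundary.
\end{thm}
\begin{pf}
A component which is a sphere contributes only a line as a tensor factor, so we may ignore such components. Call a compact set $K$ {\it small} if it lies in the interior of a finite disjoint union $W$ of smoothly embedded closed disks in the interior of $\Sigma$.

Suppose that $J=J'$ outside a small set $K$. We perturb $\partial W$ to make it analytic, and parametrize it. Cutting along it gives
$$M(\Sigma,J)\cong M(\Sigma\setminus W^\circ)_{1\dots1}\otimes M(W,J),$$
and similarly for $J'$. The first factor is the same for $J$ and $J'$, and the second factor is a line. This defines an isomorphism $\Theta_W(J,J')$ up to a scalar. Conditions (i) and (ii) force $\Theta(J,J')\doteq\Theta_W(J,J')$.

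If $W'$ is a second choice which lies in the interior of $W$, then cutting along both $\partial W$ and $\partial W'$ shows that $\Theta_W\doteq\Theta_{W'}$. Given any two choices $W_1$ and $W_2$, take a compact smooth neighborhood of $K$ in the interior of $W_1\cap W_2$. Each of its boundary circles bounds a disk in $W_1$ and a disk in $W_2$. These disks coincide, as there are no spheres. Adding them to the neighborhood gives a choice $W'$ inside both $W_1$ and $W_2$. Thus $\Theta(J,J')$ is well defined when $J$ and $J'$ differ on a small set. We call this a {\it small move}. Condition (i) holds for three structures which agree outside one small set.

Now fix a compact set $K$ in the interior of $\Sigma$. Identify the structures which agree with the given one outside $K$ with Beltrami coefficients supported in $K$. These form a convex set. Choose a smooth partition of unity $\chi_1,\dots,\chi_N$ on $K$ which is so fine that the union of any two of the supports is small. Given $J^0,\dots,J^p$, put
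$$J_a=\sum_i\chi_iJ^{a_i}\qquad\big(a\in\{0,\dots,p\}^N\big).$$
We regard the $J_a$ as the vertices of a product of $N$ simplices of dimension $p$. Each edge is a small move. The vertices of each two-dimensional face, whether a triangle or a square, agree outside one small set, so the moves around that face commute. The $2$-skeleton is simply connected. Hence the composite along a path of edges depends only on its endpoints.

Define $\Theta(J^0,J^1)$ to be the composite from $(0,\dots,0)$ to $(1,\dots,1)$. The case $p=2$ proves (i). If $J^0$ and $J^1$ agree outside a small set, then so do all the $J_a$, and we recover the earlier definition. Any two structures are joined by a chain of small moves. Therefore this is the only extension satisfying (i), and it does not depend on the partition of unity or on $K$. It suffices to check (ii) for small moves, where it follows from naturality and from the independence of the order of sewing.

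If $\phi$ is supported in the interior of a disk $W$, then naturality shows that $M(\phi)$ is the identity of $M(\Sigma\setminus W^\circ)_{1\dots1}$ tensored with an isomorphism of lines. So $M(\phi)\doteq\Theta(J,\phi_*J)$. By the fragmentation lemma \cite{banyaga}, every diffeomorphism which is isotopic to the identity through diffeomorphisms supported in the interior is a product of such maps.
\end{pf}

\begin{rmk}\label{transport}
The theorem gives a projective action $\phi\mapsto\Theta(\phi_*J,J)M(\phi)$ of the mapping class group on $M(\Sigma,J)$. It also makes the spaces $M(X_t)$ of any holomorphic family into a projectively flat bundle. Indeed, a local smooth trivialization of the family which respects the collars gives structures $J_t\in\cJ(X_0)$. The resulting {\it flat transport} $M(X_0)\to M(X_t)$ does not depend on the trivialization, by the last statement of the theorem.
\end{rmk}

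\begin{defn}
Let $M$ be an abstract modular functor over $\C$. An {\it abstract unitary conformal field theory based on $M$} consists of nonzero Hilbert spaces $H_\lambda$ for $\lambda\in\Phi$, inner products on the graded spaces $M(X)$, and linear maps $Z$. For $X$ connected with nonempty boundary, $Z$ sends each graded piece of $M(X)$ to bounded operators from the tensor product of the inbound spaces $H_\lambda$ to the tensor product of the outbound ones. We require the following.
\begin{enumerate}
\item Isomorphisms of worldsheets act unitarily and preserve $Z$.
\item In the situation of Definition \ref{cft} (i), the isomorphism
$$\bigoplus_\lambda M(X)_\lambda\otimes M(Y)_\lambda\longrightarrow M(W)$$
is a multiple of a unitary. The operator of the image of $e\otimes e'$ is the composite of $Z(e)$ and $Z(e')$.
\item There are graded antiunitary maps $M(X)\to M(X^\dagger)$ under which $Z(e)$ corresponds to $Z(e)^*$.
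\item Nonzero homogeneous vectors of $M(A_r)$ act injectively.
\end{enumerate}
\end{defn}

\begin{thm}\label{weak}
Let $Z$ be an abstract unitary conformal field theory based on $M$. Let $X_t$ be a holomorphic family of connected worldsheets with nonempty boundary, and fix a coloring. For $t$ near $0$, the flat transport has representatives $\Theta_t:M(X_0)\to M(X_t)$ such that $t\mapsto Z(\Theta_te)$ is real analytic for every vector $e$ with this coloring.
\end{thm}
\begin{pf}
Put $H^\sharp=\bigoplus_\lambda H_\lambda\otimes\overline{H_\lambda}$ and
$$Z^\sharp(X)=\sum_eZ(e)\otimes\overline{Z(e)},$$
where $e$ runs through a homogeneous orthonormal basis of $M(X)$. The four conditions imply that $Z^\sharp$ satisfies Definition \ref{cft}.

Let $N_t$ be one of the families of annuli in Lemma \ref{localform}, and let $\lambda$ be the color of its boundary circle in $X_t$. Let $z_t$ be the operator of a unit vector in the line $M(N_t)_{\lambda\lambda}$. By Theorem \ref{main}, there are nonzero scalars $a_t$ such that $a_t\,z_t\otimes\bar z_t$ is analytic. Since $z_0\ne0$, some matrix coefficient $\omega$ satisfies $\omega(z_0)\ne0$. Applying it to the second factor shows that $a_t\,\overline{\omega(z_t)}\,z_t$ is analytic, and nonzero for $t$ near $0$. So there are nonzero vectors $e_t\in M(N_t)_{\lambda\lambda}$ with $Z(e_t)$ analytic.

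Sewing with these vectors, one for each boundary circle, identifies the part of $M(X')$ with the given coloring with the corresponding part of $M(X_t)$. By Theorem \ref{flat} (ii), the resulting isomorphism between these parts of $M(X_0)$ and $M(X_t)$ represents the flat transport. Under it, $Z$ is a fixed operator composed with the analytic operators $Z(e_t)$.
\end{pf}

Thus, for unitary theories and up to scalars, the dependence on families of worldsheets is determined by the discrete pseudo algebra, and it is always analytic.

\end{document}
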